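\documentclass[10pt,letterpaper]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\mfr}[1]{\mathfrak{#1}}
\newcommand{\mcl}[1]{\mathcal{#1}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\opL}{\mathbf{L}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\cyc}{\sum_{\mathrm{cyc}}}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}

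\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[Linear stability of solvsolitons]{A short proof of the linear stability of solvsolitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every expanding algebraic Ricci soliton on a simply connected solvable Lie group, other than the hyperbolic plane, is strictly linearly stable under curvature-normalized Ricci flow. This contains the stability theorem of Jablonski, Petersen, and Williams, which was proved one family at a time and partly by computer, and it settles their conjecture for solvsolitons. The proof combines a Bochner inequality, valid on every Lie group, with a bound for the Lie bracket in terms of the soliton derivation. Both come from sums of squares that can be checked by hand.
\end{abstract}

\maketitle

\tableofcontents

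\section{Introduction}\label{sec:intro}

Ricci flow changes a Ricci soliton only by scaling and diffeomorphisms, so solitons become fixed points once the flow is normalized. One then wants to know whether they attract nearby solutions. In the approach of Guenther, Isenberg, and Knopf \cite{GIK2002,GIK2006}, one first finds a spectral gap at the fixed point and then deduces convergence from it. This paper concerns the first task, for left-invariant solitons on solvable Lie groups. For the second, see \cite{WilliamsWu}.

A soliton $\Rc = \lambda g + \half \mcl{L}_X g$ is fixed by the \textit{curvature-normalized Ricci flow}
\[ \partial_t g = -2\Rc + 2\lambda g + \mcl{L}_X g, \]
whose linearization in the DeTurck gauge is
\begin{equation}\label{eq:lin}
\opL h := \Delta_L h + 2\lambda h + \mcl{L}_X h.
\end{equation}
Here $\Delta_L$ is the Lichnerowicz Laplacian. Write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L^2$ inner product and norm. The soliton is \textit{strictly linearly stable} if, for some $\epsilon>0$,
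\[ (\opL h,h) \leq -\epsilon \|h\|^2 \]
for every smooth, compactly supported symmetric 2-tensor $h$. The inequality then passes to the closure of $\opL$ in $L^2$.

A \textit{solvsoliton} is a left-invariant metric on a simply connected solvable Lie group, with Lie algebra $\mfr{s}$, such that
\begin{equation}\label{eq:alg}
\Ric = \lambda \id + D, \qquad D \in \Der(\mfr{s}).
\end{equation}
It is a Ricci soliton with constant $\lambda$, and it is called a \textit{nilsoliton} when $\mfr{s}$ is nilpotent. Einstein metrics ($D=0$) are included. We always take $\lambda<0$, which is automatic unless the metric is flat \cite[Proposition 4.6]{Lauret2011}.

The solitons on $\mathrm{Nil}^3$, $\mathrm{Sol}^3$, and $\mathrm{Nil}^4$ were treated in \cite{GIK2006}. Jablonski, Petersen, and Williams \cite{JPW1} then proved strict linear stability for the families listed in Corollary \ref{cor:list} below. They discard the derivative terms in Koiso's Bochner formula and estimate the remaining curvature term separately for each family. This requires the classification of nilsolitons up to dimension six, eigenvalue computations by computer, and long estimates for two-step nilpotent algebras and their extensions. They also exhibit solvsolitons for which their criteria fail. In \cite{JPW2} they check several hundred further examples and conjecture that strict linear stability always holds. The hyperbolic plane must be left out, as they observe in \cite{JPW1}. We know of no other proof of their theorem.

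We keep the derivative terms, and this lets one argument cover every case. For a metric Lie algebra with orthonormal basis $\{e_i\}$, define symmetric operators $A$, $B$, $K$ and the \textit{mean curvature vector} $H$ by
\begin{equation}\label{eq:ABK}
\begin{aligned}
A &:= \sum_i \ad_{e_i}^* \ad_{e_i}, &\qquad \ip{KU,V} &:= \tr(\ad_U \ad_V), \\
B &:= \sum_i \ad_{e_i} \ad_{e_i}^*, &\qquad \ip{H,U} &:= \tr \ad_U.
\end{aligned}
\end{equation}

In Section \ref{sec:criterion} we prove the following inequality, in which $\Ro$ denotes the curvature tensor acting on symmetric 2-tensors. The soliton equation plays no part in it.

\begin{prop}\label{prop:bochner}
On a Lie group with a left-invariant metric, set
\[ W := \tfrac13 A + \tfrac1{15} B - \tfrac1{10} K. \]
Then every smooth, compactly supported symmetric 2-tensor $h$ satisfies
\[ \|\nabla h\|^2 - 2(\Ro h,h) \geq \tfrac14 |H|^2 \|h\|^2 - \int \tr(Wh^2). \]
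\end{prop}

In Section \ref{sec:solv} we show that the soliton equation bounds $W$ by $\frac23|\lambda|$ in every dimension. The bound comes from the next result.

\begin{prop}\label{prop:bracket}
A solvsoliton in Lauret's normal form (Theorem \ref{thm:lauret}) satisfies
\[ B \leq 2(D+\ad_H). \]
\end{prop}

In Section \ref{sec:stability} we combine the two propositions to obtain the main result.

\begin{thm}\label{thm:main}
Every solvsoliton other than a hyperbolic plane is strictly linearly stable. More precisely,
\[ (\opL h,h) \leq -\tfrac{1}{30}|\lambda| \, \|h\|^2 \]
for every smooth, compactly supported symmetric 2-tensor $h$.
\end{thm}

\begin{cor}[{\cite[Theorem 1.10]{JPW1}}]\label{cor:list}
Strict linear stability holds for
\begin{enumerate}
\item the nilsolitons of dimension at most six, and Lauret's curve of seven-dimensional nilsolitons \cite{Lauret2002};
\item the nilsolitons of step one or two;
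\item the solvsolitons of dimension four with Heisenberg nilradical;
\item an open set (in fact, all) of the solvsolitons with an abelian nilradical of codimension one and dimension at least two;
\item the one-dimensional Einstein extensions of the nilsolitons in \textup{(1)} of dimension at least two, of the generalized Heisenberg algebras, and of the free two-step nilpotent algebras;
\item Heber's $(8m^2-6m-8)$-parameter family of negatively curved Einstein solvmanifolds through $\mathbb{H}H^{m+1}$, for each $m \geq 2$ \cite{Heber};
\item Heber's $84$-parameter family through the Cayley hyperbolic plane.
\end{enumerate}
Moreover, each solvsoliton $\mfr{n} \rtimes \mfr{a}$ with $0<\dim \mfr{a}<\rank(\mfr{n})$ has a neighborhood of strictly linearly stable metrics in the moduli space of solvsoliton extensions of $\mfr{n}$.
\end{cor}

Here $\rank(\mfr{n})$ is the dimension of a maximal abelian algebra of symmetric derivations of $\mfr{n}$.

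Several ingredients are borrowed. We start, as \cite{JPW1} does, from Koiso's formula \cite{Koiso} and Lauret's structure theorem \cite{Lauret2011}. Formulas \eqref{eq:energy} and \eqref{eq:koiso}, and the device of writing the curvature term through sectional curvatures, appear in \cite{JPW1}, and we derive them again below. The term $\frac14|H|^2$ is gained by the method of McKean \cite{McKean} and Donnelly and Xavier \cite{DX}; for a related argument on gradient solitons, see \cite{Deruelle,LT}. The moment map identities \eqref{eq:moment} and \eqref{eq:Phi} belong to the theory developed by Heber and Lauret; see \cite{Heber} and the proof of \cite[Lemma 4.7]{Lauret2011}. As far as we know, the two propositions are new.

\section{A criterion for linear stability}\label{sec:criterion}

In this section we rewrite $(\opL h,h)$ and prove Proposition \ref{prop:bochner}. After integrating by parts, the proposition reduces to an inequality in six real variables.

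Throughout, $h$ is smooth and compactly supported, and it is identified with a symmetric endomorphism. Inner products of tensors are sums over all ordered tuples of indices. We have $(\Ro h)_{ij} = \sum_{pq} R_{ipqj}h_{pq}$, where $R_{ijji}$ is a sectional curvature. Set
\[ \mcl{E}(h) := \|\nabla h\|^2 - 2(\Ro h,h). \]

\subsection{Rewriting the linearization}

On a solvsoliton, the trace of the soliton equation gives $\dv X = \scal - \lambda \dim \mfr{s} = \tr D$. We also have
\begin{align*}
\Delta_L h &= -\nabla^*\nabla h + 2\Ro h - \Ric \circ h - h \circ \Ric, \\
\ip{\mcl{L}_X h,h} &= \half X(|h|^2) + \ip{\mcl{L}_X g,h^2} = \half X(|h|^2) + 2\ip{\Ric \circ h,h} - 2\lambda |h|^2.
\end{align*}
Inserting these in \eqref{eq:lin} and integrating, we get
\begin{equation}\label{eq:energy}
-(\opL h,h) = \mcl{E}(h) + \half (\tr D) \|h\|^2.
\end{equation}
In particular, this quadratic form depends only on the metric and on $\lambda$.

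\subsection{Bochner formulas}

Let $C_{ijk} := \nabla_i h_{jk} - \nabla_j h_{ik}$ and $(\dv h)_k := \sum_i \nabla_i h_{ik}$. Integration by parts and the Ricci identity give
\[ \|\nabla h\|^2 - \half\|C\|^2 = \int \sum_{ijk} \nabla_i h_{jk} \nabla_j h_{ik} = \|\dv h\|^2 + (\Ro h - \Ric \circ h,h). \]
This is Koiso's formula, which we write as
\begin{equation}\label{eq:koiso}
\mcl{E}(h) = \half\|C\|^2 + \|\dv h\|^2 - (\Ro h + \Ric \circ h,h).
\end{equation}

For the rest of the section, the manifold is any Lie group with a left-invariant metric, and $\{e_i\}$ is a left-invariant orthonormal frame. Put
\[ c_{ijk} := \ip{[e_i,e_j],e_k}, \qquad \Gamma_{ijk} := \ip{\nabla_{e_i} e_j,e_k} = \half(c_{ijk} - c_{jki} + c_{kij}). \]
Then $H_i = \sum_j c_{ijj} = -\dv e_i$. We now modify the two squares in \eqref{eq:koiso}, first using $H$ and then using the full bracket. Define
\[ T_{ijk} := C_{ijk} - \half(H_i h_{jk} - H_j h_{ik}), \qquad u := \dv h + \half hH. \]
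Expanding the squares gives
\[ \half|T|^2 + |u|^2 = \half|C|^2 + |\dv h|^2 + \tfrac14|H|^2|h|^2 - \half H(|h|^2) + \ip{\dv(h^2),H}. \]
Since $\dv H = -|H|^2$ and $\ip{\nabla_U H,U} = -\ip{\ad_H U,U}$, the last two terms integrate to $-\half|H|^2\|h\|^2 + \int \tr(\ad_H h^2)$. Hence \eqref{eq:koiso} becomes
\begin{equation}\label{eq:shifted}
\mcl{E}(h) = \tfrac14|H|^2\|h\|^2 + \half\|T\|^2 + \|u\|^2 - \int q,
\end{equation}
where
\[ q := \ip{\Ro h,h} + \tr\big((\Ric + \ad_H)h^2\big). \]

The operators $\partial_i := e_i - \half H_i$ are skew-symmetric on compactly supported functions. Applying them to the components of $h$, define
\begin{align*}
w_k &:= \sum_i \partial_i h_{ik}, & T^0_{ijk} &:= T_{ijk} - \partial_i h_{jk} + \partial_j h_{ik}, \\
v_k &:= \sum_{ij} c_{kij}h_{ij}, & S_{ijk} &:= \sum_\ell (h_{i\ell}c_{\ell jk} + h_{j\ell}c_{i\ell k} + h_{k\ell}c_{ij\ell}).
\end{align*}
These tensors do not depend on the choice of left-invariant orthonormal frame. At any one point we may therefore assume that $h$ is diagonal, with eigenvalues $h_i$. At that point,
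\begin{equation}\label{eq:nabla-h}
\nabla_i h_{jk} = e_i(h_{jk}) + \Gamma_{ijk}(h_j - h_k).
\end{equation}
Set $j=i$, sum, and use $\Gamma_{iik} = c_{kii}$ to see that $u = w+v$.

\begin{lem}\label{lem:null}
We have $(S,T-T^0) + 2(w,v) = 0$.
\end{lem}

\begin{proof}
As $S_{ijk}$ is skew in $i$ and $j$, renaming indices gives
\[ \half\ip{S,T-T^0} = \sum_{ijk} S_{ijk}\,\partial_i h_{jk} = \sum_{i\ell} h_{i\ell}\,\partial_i v_\ell + \sum_{ijk\ell} c_{ijk}(h_{j\ell}\,\partial_i h_{k\ell} + h_{k\ell}\,\partial_i h_{j\ell}). \]
By the skew-symmetry of $\partial_i$, the first sum on the right integrates to $-(w,v)$ and the second integrates to zero.
\end{proof}

Let $\bar S_{ijk} := S_{ijk} - \frac13(S_{ijk}+S_{jki}+S_{kij})$. The cyclic sum of $T$ vanishes, so $\ip{S,T} = \ip{\bar S,T}$. Add $\frac25$ times the identity of Lemma \ref{lem:null} to $\half\|T\|^2 + \|w+v\|^2$ and complete the squares:
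\begin{align*}
\half\|T\|^2 + \|u\|^2
&= \half\|T + \tfrac25 \bar S\|^2 + \|w + \tfrac75 v\|^2 \\
&\quad - \tfrac25(S,T^0) - \tfrac{2}{25}\|\bar S\|^2 - \tfrac{24}{25}\|v\|^2.
\end{align*}
Together with \eqref{eq:shifted}, this shows that
\begin{equation}\label{eq:reduced}
\mcl{E}(h) \geq \tfrac14|H|^2\|h\|^2 - \int Z, \qquad Z := q + |v|^2 + \tfrac25\ip{S,T^0} + \tfrac{2}{25}|\bar S|^2.
\end{equation}
By \eqref{eq:nabla-h}, $Z$ contains no derivatives of $h$. It remains to prove that $Z \leq \tr(Wh^2)$.

\subsection{Curvature}

We work at a point where $h$ is diagonal. The definition of the curvature tensor gives Milnor's formula \cite[Lemma 1.1]{Milnor}, which is also valid for $i=j$:
\[ R_{ijji} = \sum_k (\kappa_{ijk} - c_{kii}c_{kjj}), \qquad \kappa_{ijk} := c_{ijk}\Gamma_{kij} - \Gamma_{ijk}\Gamma_{jki} = \kappa_{jik}. \]
Thus $\ip{\Ro h,h} = \sum_{ijk}\kappa_{ijk}h_ih_j - |v|^2$ and $(\Ric+\ad_H)_{ii} = \sum_{jk}\kappa_{ijk}$, so that
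\begin{equation}\label{eq:q}
q + |v|^2 = \half \sum_{ijk} \kappa_{ijk}(h_i+h_j)^2.
\end{equation}

Every term of $Z$ is now a sum over ordered triples $(i,j,k)$, with repetitions allowed. For one such triple, write
\[ (c_1,c_2,c_3) := (c_{jki},c_{kij},c_{ijk}), \qquad (t_1,t_2,t_3) := (h_i,h_j,h_k). \]
A cyclic permutation of $(i,j,k)$ permutes the labels $1,2,3$ cyclically. We write $\cyc$ for the sum over these three permutations, and we extend each definition below cyclically. Put
\begin{align*}
s &:= \tfrac13(t_1+t_2+t_3), & \bar c_3 &:= c_3 - \tfrac13(c_1+c_2+c_3), \\
\bar t_3 &:= t_3 - s, & \gamma_3 &:= \Gamma_{kij} = \half(c_1+c_2-c_3),
\end{align*}
and
\begin{equation}\label{eq:kappa}
\kappa_3 := \kappa_{ijk} = c_3\gamma_3 - \gamma_1\gamma_2 = \tfrac14(c_1-c_2)^2 + \half c_3(c_1+c_2) - \tfrac34 c_3^2.
\end{equation}
In this notation,
\[ S_{ijk} = 3sc_3, \qquad \bar S_{ijk} = 3s\bar c_3, \qquad T^0_{ijk} = \gamma_1(t_2-t_3) - \gamma_2(t_3-t_1). \]
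Now $c_3 = \gamma_1+\gamma_2$, the quantity $\kappa_3 + 2\gamma_1\gamma_2$ is symmetric in the three labels, and $\cyc \bar t_3 = 0$. It follows that
\[ \cyc c_3 T^0_{ijk} = \cyc \gamma_1\gamma_2(t_1+t_2-2t_3) = \tfrac32 \cyc \kappa_3 \bar t_3. \]
Substitute this, \eqref{eq:q}, and $t_1+t_2 = 2s-\bar t_3$ into the definition of $Z$. Averaging over cyclic permutations, we obtain
\begin{equation}\label{eq:Lambda}
Z = \tfrac16 \sum_{ijk} \Lambda, \qquad \Lambda := \cyc \Big( \kappa_3\big(\bar t_3^{\,2} - \tfrac25 s\bar t_3 + 4s^2\big) + \tfrac{36}{25}s^2\bar c_3^{\,2} \Big).
\end{equation}

\subsection{Estimates}

\begin{lem}\label{lem:six}
Let $\omega_3 := \frac13(c_1^2+c_2^2) + \frac{2}{15}c_3^2 + \frac15 c_1c_2$. For all real $c_1,c_2,c_3,t_1,t_2,t_3$,
\[ \Lambda \leq \cyc \omega_3 t_3^2. \]
\end{lem}

\begin{proof}
Since $t_3 = \bar t_3 + s$, we must show that
\begin{equation}\label{eq:difference}
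\cyc \Big( (\omega_3-\kappa_3)\bar t_3^{\,2} + (2\omega_3+\tfrac25\kappa_3)s\bar t_3 + (\omega_3 - 4\kappa_3 - \tfrac{36}{25}\bar c_3^{\,2})s^2 \Big)
\end{equation}
is non-negative. Put $m_3 := c_1+c_2$ and $p_3 := m_3+4c_3$. From \eqref{eq:kappa},
\begin{align*}
\omega_3 - \kappa_3 &= \tfrac1{60}p_3^2 + \tfrac1{60}(4m_3^2 - 6m_3c_3 + 5c_3^2) + \tfrac{8}{15}(c_3-c_1)(c_3-c_2), \\
2\omega_3 + \tfrac25\kappa_3 &= -\tfrac45 c_3^2 + \cyc\big(\tfrac{23}{30}c_3^2 + \tfrac15 c_1c_2\big), \\
\cyc (\omega_3 - 4\kappa_3) &= \tfrac95 \cyc (c_3^2 - c_1c_2) = \tfrac{27}{10}\cyc \bar c_3^{\,2}.
\end{align*}
The middle term of the first line is non-negative. The last term of that line also makes a non-negative contribution to \eqref{eq:difference}, because $2\bar t_1\bar t_2 = \bar t_3^{\,2} - \bar t_1^{\,2} - \bar t_2^{\,2}$ implies
\[ \cyc (c_3-c_1)(c_3-c_2)\bar t_3^{\,2} = \Big(\cyc c_3\bar t_3\Big)^2. \]
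In the second line, symmetric terms contribute nothing, as $\cyc \bar t_3 = 0$. Since $p_3\bar c_3 = 3c_3^2 - \frac13(c_1+c_2+c_3)^2$, that line may be replaced by $-\frac{4}{15}p_3\bar c_3$. Therefore \eqref{eq:difference} is at least
\[ \cyc \Big( \tfrac1{60}p_3^2\bar t_3^{\,2} - \tfrac4{15}p_3\bar t_3 \, s\bar c_3 + \tfrac{63}{50}s^2\bar c_3^{\,2} \Big) = \cyc \Big( \tfrac1{60}(p_3\bar t_3 - 8s\bar c_3)^2 + \tfrac{29}{150}s^2\bar c_3^{\,2} \Big), \]
which is non-negative.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bochner}]
By \eqref{eq:ABK},
\[ A_{kk} = \sum_{ij} c_{kij}^2 = \sum_{ij} c_{jki}^2, \qquad B_{kk} = \sum_{ij} c_{ijk}^2, \qquad K_{kk} = -\sum_{ij} c_{jki}c_{kij}. \]
So \eqref{eq:Lambda} and Lemma \ref{lem:six} give
\[ Z \leq \half \sum_{ijk} \Big( \tfrac13(c_{jki}^2 + c_{kij}^2) + \tfrac2{15}c_{ijk}^2 + \tfrac15 c_{jki}c_{kij} \Big) h_k^2 = \tr(Wh^2), \]
and the proposition follows from \eqref{eq:reduced}.
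\end{proof}

\section{The bracket of a solvsoliton}\label{sec:solv}

In this section we prove Proposition \ref{prop:bracket}. Multiplying the metric by $|\lambda|$ divides $\opL$, $B$, $D$, and $\ad_H$ by $|\lambda|$, so from now on we assume that $\lambda=-1$.

\subsection{Construction}

We use the following normal form.

\begin{thm}[{Lauret \cite[Section 4]{Lauret2011}}]\label{thm:lauret}
A solvsoliton with $\lambda=-1$ is isometric to one with the same constant whose Lie algebra is an orthogonal semi-direct product $\mfr{s} = \mfr{n} \rtimes \mfr{a}$, where
\begin{itemize}
\item[(a)] the nilradical $\mfr{n}$ is a nilsoliton, with $\Ric_{\mfr{n}} = -\id + D_{\mfr{n}}$;
\item[(b)] $\mfr{a}$ is an abelian algebra of symmetric derivations of $\mfr{n}$, and $|U|^2 = \tr(\ad_U^2)$ for $U \in \mfr{a}$;
\item[(c)] $D|_{\mfr{a}} = 0$ and $D|_{\mfr{n}} = D_{\mfr{n}} - \ad_H|_{\mfr{n}}$.
\end{itemize}
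\end{thm}

Fix such an algebra. We have $H \in \mfr{a}$, so
\[ F := D + \ad_H \]
is a symmetric derivation. It equals $D_{\mfr{n}}$ on $\mfr{n}$ and vanishes on $\mfr{a}$. The nilradical lies in the kernel of the Killing form, so (b) says that $K$ is the orthogonal projection onto $\mfr{a}$. The standard formula for the Ricci operator \cite[7.38]{Besse} reads $\Ric = \frac14 B - \half A - \half K - \ad_H$. Thus \eqref{eq:alg} becomes
\begin{equation}\label{eq:M}
M := \tfrac14 B - \half A = F - \id + \half K.
\end{equation}

Let $\mu$ denote the bracket, and let $\pi$ be the representation of $\End(\mfr{s})$ on $\wedge^2\mfr{s}^* \otimes \mfr{s}$ given by
\[ (\pi(P)\nu)(U,V) := P\nu(U,V) - \nu(PU,V) - \nu(U,PV). \]
Then $\pi(P)^* = \pi(P^*)$, and $\pi(P)\mu = 0$ exactly when $P$ is a derivation. Directly from \eqref{eq:ABK},
\begin{equation}\label{eq:moment}
\ip{\pi(P)\mu,\mu} = \tr(BP) - 2\tr(AP) = 4\tr(MP).
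\end{equation}
For $P=F$ and $P=\ad_H$, equations \eqref{eq:M} and \eqref{eq:moment} give $\tr(FP) = \tr P$. Also $\tr(\ad_H^2) = |H|^2 = \tr\ad_H$. Expanding $\tr(F-\ad_H)^2$, we find
\begin{equation}\label{eq:trD}
\tr D = \tr F - |H|^2 = \tr D^2 \geq 0.
\end{equation}

\subsection{Estimates}

We must show that $B \leq 2F$. To each common eigenvector of $B$ and $F$ we attach two 3-tensors $\Phi$ and $\Psi$, and we expand $|\Phi+\Psi|^2$.

\begin{proof}[Proof of Proposition \ref{prop:bracket}]
Write $\rho_i := \ad_{e_i}$. As $F$ is a symmetric derivation,
\[ [F,B] = \sum_{ij} F_{ij}(\rho_j\rho_i^* - \rho_i\rho_j^*) = 0. \]
Both $B$ and $F$ vanish on $\mfr{a}$. It is therefore enough to take a unit vector $Y \in \mfr{n}$ with $BY = bY$ and $FY = dY$, and to prove that $b \leq 2d$. By \eqref{eq:M},
\begin{equation}\label{eq:a}
a := \ip{AY,Y} = \half b + 2 - 2d.
\end{equation}

Let $E := \ad_Y$, and define a skew-symmetric operator $J$ by $\ip{U,JV} := \ip{[U,V],Y}$, with entries $J_{ij} = \ip{e_i,Je_j}$. The definitions give
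\[ |E|^2 = a, \qquad |J|^2 = b, \qquad \sum_{ij} J_{ij}[e_i,e_j] = bY. \]
We also have
\[ [F,E] = dE, \qquad FJ+JF = dJ, \qquad KE = 0, \qquad JK = EK. \]
The first two of these hold because $F$ is a symmetric derivation, the third because $\mfr{n}$ is an ideal, and the last because $\ad_V$ is symmetric for $V \in \mfr{a}$. Now set
\[ \Phi := \pi(E^*)\mu, \qquad \Psi_{ijk} := (\rho_k J + J\rho_k^*)_{ij}, \]
and regard $\Phi$ as the 3-tensor $\Phi_{ijk} = \ip{\Phi(e_i,e_j),e_k}$.

\smallskip
\textit{The norm of $\Phi$.} Since $\pi(E)\mu = 0$, equations \eqref{eq:moment} and \eqref{eq:M} give
\begin{equation}\label{eq:Phi}
|\Phi|^2 = \ip{\pi([E,E^*])\mu,\mu} = 4\ip{[M,E],E} = 4da - 2|EK|^2.
\end{equation}

\smallskip
\textit{The norm of $\Psi$.} For any operator $\rho$ we have
\[ |\rho J + J\rho^*|^2 - |\rho^*J + J\rho|^2 = 2|\rho J|^2 - 2|J\rho|^2, \]
because both squares have the cross term $-2\tr(\rho J\rho J)$. The Jacobi identity says that
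\[ (\rho_k^*J + J\rho_k)_{ij} = \ip{[e_k,[e_i,e_j]],Y} = (J\rho_i)_{kj}, \]
so $\sum_k |\rho_k^*J + J\rho_k|^2 = \sum_k |J\rho_k|^2$. Therefore
\[ |\Psi|^2 = \sum_k \big( 2|\rho_kJ|^2 - |J\rho_k|^2 \big) = \tr\big((2A-B)JJ^*\big) = -4\tr(MJJ^*). \]
From $FJ+JF = dJ$ we get $\tr(FJJ^*) = \half db$, and then \eqref{eq:M} yields
\begin{equation}\label{eq:Psi}
|\Psi|^2 = (4-2d)b - 2|EK|^2.
\end{equation}

\smallskip
\textit{The cross term.} By the skew-symmetry of $\Phi$ and of the bracket,
\[ \Phi(\rho_ke_i,e_j) = \Phi(e_j,\rho_ie_k) = \big([E^*,\rho_j] - \ad_{E^*e_j}\big)\rho_ie_k. \]
Since $J\rho_k^* = -(\rho_kJ)^*$, it follows that
\begin{equation}\label{eq:cross}
\begin{aligned}
\ip{\Phi,\Psi}
&= 2\sum_{ijk} J_{ij}\ip{\Phi(\rho_ke_i,e_j),e_k} \\
&= 2\sum_{ij} J_{ij}\Big( \tr\big(E^*[\rho_j,\rho_i]\big) - \ip{KE^*e_j,e_i} \Big) \\
&= -2ab + 2|EK|^2.
\end{aligned}
\end{equation}
The last step uses $\sum_{ij}J_{ij}[\rho_j,\rho_i] = -bE$ and $\ip{J,KE^*} = -\ip{JK,EK} = -|EK|^2$.

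\smallskip
When we combine \eqref{eq:Phi}, \eqref{eq:Psi}, and \eqref{eq:cross}, the terms $|EK|^2$ cancel. Using \eqref{eq:a}, we are left with
\[ 0 \leq |\Phi+\Psi|^2 = 4da + (4-2d)b - 4ab = -4(b-2d) - 2(b-2d)^2. \]
Hence $b \leq 2d$.
\end{proof}

\begin{cor}\label{cor:bounds}
Let $n := \dim\mfr{n}$ and $r := \dim\mfr{a}$. Then
\[ F \geq 0, \qquad \tr F \geq \tfrac13(2n+r), \qquad W \leq \tfrac23\id - \tfrac15 F - \tfrac{13}{30}K. \]
\end{cor}

\begin{proof}
The first inequality holds because $2F \geq B \geq 0$. For the second, take the trace of \eqref{eq:M} and use $\tr A = \tr B$:
\[ \tr F - n - \half r = -\tfrac14\tr B \geq -\half\tr F. \]
For the third, eliminate $A$ by \eqref{eq:M} to get $W = \frac23\id + \frac7{30}B - \frac23F - \frac{13}{30}K$, and apply $B \leq 2F$.
\end{proof}

\begin{rem}
Proposition \ref{prop:bracket} was suggested by Kostant's formula for the Laplacian on the nilradical of a Borel subalgebra \cite{Kostant}. The tensor $\Phi+\Psi$ measures the failure of the transpose of $\mu$ to be a 1-cocycle, which is the compatibility condition in Drinfeld's definition of a Lie bialgebra. The proof uses neither theory.
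\end{rem}

\section{Stability of solvsolitons}\label{sec:stability}

We now compare the upper bound for $W$ with the lower bound for $\tr F$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:energy} we may replace the soliton by its normal form, with $\lambda=-1$. Proposition \ref{prop:bochner}, together with \eqref{eq:energy} and \eqref{eq:trD}, gives
\[ -(\opL h,h) \geq \int \tr\big((\beta\id - W)h^2\big), \qquad \beta := \tfrac14|H|^2 + \half\tr D = \tfrac14(\tr F + \tr D). \]
Here $\beta \geq \frac14\tr F$, and $\beta = \half\tr F$ when $r=0$. We use Corollary \ref{cor:bounds} to check that $\beta\id - W \geq \frac1{30}\id$.

Suppose that $n \geq 4$. If $r \geq 1$ then $\tr F \geq 3$, and if $r=0$ then $\tr F \geq \frac83$. In both cases $\beta \geq \frac34$, while $W \leq \frac23\id$.

If $n \leq 3$, then $\mfr{n}$ is the Heisenberg algebra or is abelian. In the first case $\Ric_{\mfr{n}} = \diag(-t,-t,t)$, and $\Ric_{\mfr{n}} + \id$ is a derivation only for $t=\frac13$. Thus $D_{\mfr{n}} = \diag(\frac23,\frac23,\frac43)$, which gives $\beta \geq \frac23$ and $W \leq \frac8{15}\id$.

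In the abelian case $D_{\mfr{n}} = \id$, so $\tr F = n$ and $W \leq \frac7{15}\id$. We have $\beta \geq \half$ unless $n=r=1$, and that is the hyperbolic plane.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:list}]
Each metric in (1)--(7) is a solvsoliton that is flat or has dimension at least three, so Theorem \ref{thm:main} applies. In the last statement $\dim\mfr{n} \geq \rank(\mfr{n}) \geq 2$, so the theorem applies to the entire moduli space.
\end{proof}

We close by recalling why the one exception is necessary.

\begin{ex}
On the Poincar\'e disc, with complex coordinate $\zeta$, the tensor $h = \operatorname{Re}(d\zeta^2)$ is trace-free and square-integrable, and it satisfies $C=0$ and $\dv h=0$. The curvature term in \eqref{eq:koiso} vanishes on trace-free tensors in dimension two. For a cutoff function $\chi$ we therefore get
\[ -(\opL(\chi h),\chi h) = \int |\nabla\chi|^2|h|^2. \]
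Letting $\chi$ increase to $1$ with $\sup|\nabla\chi| \to 0$ shows that the hyperbolic plane is not strictly linearly stable.
\end{ex}

\end{document}
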